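\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\K}{\mathbf K}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathbf L}
\newcommand{\VV}{\mathbf V}
\newcommand{\RG}{\mathrm R\Gamma}

\title[Iwasawa Invariants at Eisenstein Primes]{Iwasawa Invariants of Elliptic Curves and Newforms at Eisenstein Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

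\begin{document}
\begin{abstract}
Suppose $E/\Q$ is an elliptic curve with good ordinary or multiplicative reduction at $p$. Greenberg conjectured that some curve isogenous to $E$ has Iwasawa invariant $\mu=0$. We prove this for $100\%$ of the curves with a rational point of order $p=5$ or $7$, and more generally for $100\%$ of the curves with any given isogeny character modulo $5$ or $7$. For every $p\ge5$ we also determine the distribution of the Iwasawa invariants of Mazur's Eisenstein newforms of prime level $N\equiv1\pmod p$: the levels with $\mu=0$ and $\lambda=2j$ have relative density $(p-1)/p^{j+1}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $p\ge5$ be a prime, and let $E/\Q$ be an elliptic curve with good ordinary or multiplicative reduction at $p$. Write $\mu(E)$ for the $\mu$-invariant of the $p^\infty$-Selmer group of $E$ over the cyclotomic $\Z_p$-extension $\Q_\infty$. Mazur \cite{mazur72} found that $\mu(E)$ can be positive, as it is for $X_0(11)$ at $p=5$. Greenberg \cite[Conj.~1.11]{greenberg} conjectured that $\mu(E')=0$ for some curve $E'$ isogenous to $E$ over $\Q$.

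Suppose that $E[p]$ has a Galois-stable line, with character $\theta$. After replacing $E$ by the quotient if necessary, $\theta$ is unramified at $p$. If $\theta$ is odd, then $\mu(E)=0$ by \cite[Prop.~5.10]{greenberg} (see also \cite{gv}). The even case, which contains the curves with a rational point of order $p$, is open. The closest earlier result is due to Trifkovi\'c \cite{trifkovic}, who used global duality to treat infinitely many curves with a point of order $3$ or $5$. Bella\"iche and Pollack \cite{bp} and Pollack and Wake \cite{pw} computed $\mu$-invariants in Eisenstein families under additional hypotheses, such as that $U_p-1$ generates the Eisenstein ideal.

In Section~\ref{sec:curves} we prove Greenberg's conjecture at $p=5$ and $7$ for a set of density one among the curves with any given $\theta$. In Section~\ref{sec:prime} we allow any $p\ge5$, and find the exact distribution of both Iwasawa invariants for the Eisenstein newforms of prime level. We do not prove the conjecture for every curve, and Section~\ref{sec:conj} describes what is left.

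Both results come from a reciprocity law of the type introduced by R\'edei \cite{redei}. It shows that $\mu=0$ as soon as a certain sum of Laurent series, one for each bad prime, is nonzero. These series are built from a cup product of cyclotomic classes; related cup and Massey products appear in \cite{ms} and \cite{wwe}. Only primes that split far up in $\Q_\infty$ can contribute poles of high order, and we show that such poles rarely cancel.

\subsection{Notation}
Let $\Gamma=\Gal(\Q_\infty/\Q)$, with topological generator $1+T$, and put
$$\Lambda=\Z_p[[T]],\qquad \Omega=\F_p[[T]],\qquad \K=\F_p((T)).$$
Let $\ord$ be the $T$-adic valuation, $\iota$ the involution induced by inversion on $\Gamma$, and $\kappa:G_\Q\to\Gamma$ the tautological character, viewed in $\Lambda^\times$ or $\Omega^\times$. Let $\omega$ be the mod $p$ cyclotomic character, and fix an isomorphism $\F_p(\omega)\cong\mu_p$. For $\ell\ne p$, let $\varphi_\ell$ be a Frobenius element and put
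$$m_\ell=\ord(\kappa(\varphi_\ell)-1).$$
This is the number of primes of $\Q_\infty$ above $\ell$. If $m$ is a power of $p$, then $m_\ell\ge m$ exactly when $\ell^{p-1}\equiv1\pmod{pm}$.

For a finite set of primes $\Sigma\ni p$, let $G_\Sigma=\Gal(\Q_\Sigma/\Q)$, where $\Q_\Sigma$ is the maximal extension unramified outside $\Sigma$ and $\infty$. All cochains are continuous. Our references for duality and Euler characteristics are \cite{nsw} and \cite{nekovar}.

Let $O$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. An \emph{ordinary lattice} is a representation $L$ of $G_\Sigma$, free of rank two over $O$, with a saturated $G_{\Q_p}$-stable line $L^+$ such that $L^-=L/L^+$ is unramified. Put $A=\Hom(L,\mu_{p^\infty})$ and $A^-=\Hom(L^+,\mu_{p^\infty})$, and let
$$S(L)=\ker\Bigl(H^1(\Q_\Sigma/\Q_\infty,A)\to H^1(\Q_{\infty,p},A^-)\oplus\bigoplus_w H^1(\Q_{\infty,w},A)\Bigr),$$
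where $w$ runs over the primes above $\Sigma\setminus\{p\}$. We write $\mu(L)=0$ if the Pontryagin dual $S(L)^\vee$ is finitely generated over $O$, and then $\lambda(L)$ is its rank. For $E$ as above, $T_pE$ is an ordinary lattice, and $S(T_pE)$ contains the Selmer group of $E$ over $\Q_\infty$ \cite[\S2]{greenberg}.

\section{Vanishing of the $\mu$-Invariant for Almost All Curves}\label{sec:curves}

\begin{theorem}\label{thm:main}
Let $p=5$ or $7$, and let $\theta:G_\Q\to\F_p^\times$ be a character. Let $\mathcal E_\theta$ be the set of elliptic curves $E/\Q$, with good ordinary or multiplicative reduction at $p$, such that $E[p]$ contains $\F_p(\theta)$. If $\mathcal E_\theta$ is nonempty, then it is infinite, and Greenberg's conjecture at $p$ holds for $100\%$ of its members, ordered by the height of $j(E)$. In particular, $\mu(E)=0$ for $100\%$ of the curves with such reduction and a rational point of order $p$.
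\end{theorem}

The proof takes eight lemmas, of which the first four hold for all $p\ge5$. Throughout the lemmas, $\theta$ is even and unramified at $p$. Put $\psi=\omega\theta^{-1}$, an odd character. Let $F$ be the abelian field cut out by $\omega$ and $\theta$, and let $H$ be the absolute Galois group of $F\Q_\infty$. Every set $\Sigma$ will contain the primes that ramify in $F$.

\begin{lemma}\label{lem:characters}
Let $\chi$ be a character of $\Gal(F/\Q)$ and let $M=\K(\chi\kappa^{\pm1})$.
\begin{enumerate}
\item The groups $H^i(\Q_\ell,M)$ vanish, except that $H^1(\Q_p,M)$ has dimension one.
\item The groups $H^i(G_\Sigma,M)$ vanish, except that $H^1(G_\Sigma,M)$ has dimension one when $\chi$ is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
The character $\kappa$ has infinite order on every decomposition group. Hence all the groups $H^0$ vanish, and so do the local groups $H^2$, by duality.

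Let $F_n$ be the layers of $F\Q_\infty/F$. Since $p\nmid[F:\Q]$, restriction and Shapiro's lemma embed $H^2(G_\Sigma,\Omega(\chi\kappa^{\pm1}))$ in $\varprojlim H^2(\Q_\Sigma/F_n,\mu_p)$. The dimension of the $n$th term is at most the $p$-rank of the class group of $F_n$ plus the number of primes of $F_n$ above $\Sigma$. The second number is bounded, and the first is bounded by the theorem of Ferrero and Washington \cite{fw}. Thus $H^2(G_\Sigma,M)=0$. The dimensions of the groups $H^1$ follow from Tate's Euler characteristic formulas for $\F_p(\chi)$, the reduction of $\Omega(\chi\kappa^{\pm1})$ modulo $T$.
\end{proof}

\begin{lemma}\label{lem:cochains}
There are a finite set $\Sigma_0$, a cocycle $u:G_{\Sigma_0}\to\Omega(\psi\kappa)$ and a cochain $e:G_{\Sigma_0}\to\Omega(\psi^2)$ such that:
\begin{enumerate}
\item the class of $u$ is a basis of $H^1(G_{\Sigma_0},\Omega(\psi\kappa))$, and $u(H)=\Omega$;
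\item $de=-u\cup u'$, where $u'=\iota\circ u$ is a cocycle with values in $\Omega(\psi\kappa^{-1})$.
\end{enumerate}
If $\theta=1$, we may take $\Sigma_0=\{p\}$.
\end{lemma}
\begin{proof}
We first choose $\Sigma_0$ so that the map
\begin{equation}\label{eq:inj}
H^2(G_{\Sigma_0},\F_p(\psi^2))\to\bigoplus_{\ell\in\Sigma_0}H^2(\Q_\ell,\F_p(\psi^2))
\end{equation}
is injective. Its kernel is dual to the finite group of classes in $H^1(G_{\Sigma_0},\F_p(\omega\psi^{-2}))$ that are locally trivial on $\Sigma_0$. This group shrinks as $\Sigma_0$ grows. A nonzero class restricts to a nonzero homomorphism on $G_F$, so by Chebotarev's theorem it is locally nontrivial somewhere. Hence a suitable $\Sigma_0$ exists. For $\theta=1$ we can take $\{p\}$, since $H^2(G_{\{p\}},\F_p(\omega^2))\cong K_2(\Z[1/p])/p=0$ by \cite{tate}.

The module $H^1(G_{\Sigma_0},\Omega(\psi\kappa))$ is torsion-free because $\psi\ne1$, so it is free of rank one by Lemma~\ref{lem:characters}. Let $u$ represent a basis. Then $u(H)$ is a closed subgroup of $\Omega$ stable under $\psi\kappa(G_\Q)$, hence an ideal. If it were contained in $T\Omega$, then $u\bmod T$ would come from $H^1(F\Q_\infty/\Q,\F_p(\psi))$. That group vanishes, since complex conjugation is central and acts by $-1$. The class of $u$ would then be divisible by $T$, a contradiction.

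As a Galois module, $\Omega(\psi^2)$ is a product of copies of $\F_p(\psi^2)$, so its cohomology is that of $\F_p(\psi^2)$ tensored with $\Omega$. At $\ell\ne p$, the class of $u\cup u'$ vanishes over $\K$ by Lemma~\ref{lem:characters}, and therefore over $\Omega$. At $p$ the local $H^2$ is zero, since $\omega\psi^{-2}$ is ramified. The injectivity of \eqref{eq:inj} now gives $e$.
\end{proof}

Fix $\Sigma_0$, $u$ and $e$. For $\ell\ne p$, there is a unique $\alpha_\ell\in\K(\psi\kappa)$ with $u=d\alpha_\ell$ on $G_{\Q_\ell}$. Then $\alpha_\ell\cup u'+e$ is a cocycle on $G_{\Q_\ell}$, and we denote its class by
$$D_\ell\in H^1(\Q_\ell,\K(\psi^2)).$$

Let $L$ be an ordinary lattice, with $\Sigma\supset\Sigma_0$, such that $V=L/\varpi L$ is an extension
\begin{equation}\label{eq:ext}
0\to k(\theta)\to V\to k(\psi)\to0.
\end{equation}
We extend scalars from $\F_p$ to $k$ without changing notation. Let $c\in H^1(G_\Sigma,k(\theta\psi^{-1}))$ be the class of \eqref{eq:ext}. As $\theta\psi=\omega$, we may define
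$$R(c)=\sum_{\ell\in\Sigma,\ \ell\ne p}\inv_\ell(c\cup D_\ell)\in\K.$$

\begin{lemma}\label{lem:reciprocity}
If $R(c)\ne0$, then $\mu(L)=0$.
\end{lemma}
\begin{proof}
Since $\psi$ is ramified at $p$, the line $k(\theta)$ maps isomorphically onto $V^-=L^-/\varpi$. Choose a basis of $V$ adapted to \eqref{eq:ext} whose second vector lies in $L^+/\varpi$. The action is then $\bigl(\begin{smallmatrix}\theta&c\psi\\0&\psi\end{smallmatrix}\bigr)$, where the cocycle $c$ vanishes on $G_{\Q_p}$.

By Lemma~\ref{lem:characters}, the only cohomology of $G_\Sigma$ with coefficients in $V\otimes\K(\kappa)$ is a line in degree one. It is spanned by a cocycle $(y,u)$, where $y$ takes values in $\K(\theta\kappa)$ and $dy=-c\cup u$. The cochain
$$b=y\cup u'+c\cup e$$
takes values in $\K(\omega)$, and $db=-c\cup u\cup u'+c\cup u\cup u'=0$.

At $p$ we have $b=y\cup u'$. At $\ell\ne p$, the cochain $y-c\cup\alpha_\ell$ is a cocycle, hence a coboundary by Lemma~\ref{lem:characters}. So the local class of $b$ is $c\cup D_\ell$. The local invariants of $b$ add up to zero, which gives
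\begin{equation}\label{eq:reciprocity}
\inv_p(y\cup u')=-R(c).
\end{equation}

For a $G_\Sigma$-module $M$ with a given $G_{\Q_p}$-quotient $M^-$, put
$$C(M)=\Cone\bigl(\RG(G_\Sigma,M)\to\RG(\Q_p,M^-)\bigr)[-1].$$
Let $\LL=L\otimes\Lambda(\kappa)$ and $\VV=\LL/\varpi$, with the quotients induced by $L^-$. If $R(c)\neq0$, then $y$ spans $H^1(\Q_p,\K(\theta\kappa))$ by \eqref{eq:reciprocity}, so $C(\VV)\otimes\K$ is acyclic. Thus $H^i(C(\VV))$ is finite for all $i$. This group contains $H^i(C(\LL))/\varpi$, so the compact module $H^i(C(\LL))$ is finitely generated over $O$. Finally, Poitou--Tate duality, in the form \cite[Thm.~6.3.4]{nekovar}, gives an exact sequence
\begin{multline}\label{eq:pt}
0\to H^3(C(\LL))^\vee\to H^0(\Q_\infty,A)\to H^0(\Q_{\infty,p},A^-)\oplus\bigoplus_wH^0(\Q_{\infty,w},A)\\
\to H^2(C(\LL))^\vee\to S(L)\to0.
\end{multline}
Hence $S(L)^\vee$ is a submodule of $H^2(C(\LL))$.
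\end{proof}

For $\ell\notin\Sigma_0$, define
\begin{equation}\label{eq:delta}
\delta_\ell=\frac{u(\varphi_\ell)\,u'(\varphi_\ell)}{\psi\kappa(\varphi_\ell)-1}+e(\varphi_\ell)\in T^{-m_\ell}\Omega.
\end{equation}
This Laurent series does not depend on $L$.

\begin{lemma}\label{lem:local}
For $\ell\notin\Sigma_0$ we have $\inv_\ell(c\cup D_\ell)=c_\ell\delta_\ell$, where $c_\ell\in k$ is a linear function of the restriction of $c$ to inertia at $\ell$. Moreover, $c_\ell\ne0$ if and only if $c$ is ramified at $\ell$.
\end{lemma}
\begin{proof}
We have $\alpha_\ell=u(\varphi_\ell)/(\psi\kappa(\varphi_\ell)-1)$, so $\alpha_\ell\cup u'+e$ is an unramified cocycle with value $\delta_\ell$ at $\varphi_\ell$. If $\psi^2(\varphi_\ell)\ne1$, then $D_\ell=0$ and every class in $H^1(\Q_\ell,k(\omega\psi^{-2}))$ is unramified, so we put $c_\ell=0$. Otherwise $D_\ell=\delta_\ell n_\ell$, where $n_\ell$ generates the unramified part of $H^1(\Q_\ell,\F_p(\psi^2))$, and we put $c_\ell=\inv_\ell(c\cup n_\ell)$. The claims follow because the unramified subgroups are exact annihilators of each other.
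\end{proof}

For the rest of this section, $p=5$ or $7$ and $\mathcal E_\theta\neq\emptyset$. Let $Y_\theta$ be the twist of $Y_1(p)$ that classifies elliptic curves with an embedding $\F_p(\theta)\hookrightarrow E[p]$. It has genus zero and a rational point, so we may identify its compactification with $\PP^1$. There are $(p-1)/2$ cusps of width $1$ and as many of width $p$. Both sets are Galois-stable, and all the cusps are rational over $F$. The cusps are therefore the zeros of a separable binary form $f\in\Z[x,y]$ of degree $p-1$, whose irreducible factors have degree at most $3$.

Choose a finite set $\Sigma_1\supset\Sigma_0\cup\{2,3,5,7\}$ such that the identification with $\PP^1$ extends over $\Z[1/\Sigma_1]$ and $f$ is separable modulo every $\ell\notin\Sigma_1$. Write $t\in Y_\theta(\Q)$ as $(x:y)$ with $x,y$ coprime, and call $\max(|x|,|y|)$ its height. Let $E_t$ be the corresponding curve. The Weil pairing makes $E_t[p]$ an extension \eqref{eq:ext}, whose class we call $c(t)$.

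For $\ell\notin\Sigma_1$, we define the \emph{type} $\xi_\ell(t)$ as follows. It is $\emptyset$ if $\ell\nmid f(x,y)$. Otherwise it is $(r,v)$, where $r$ is the root of $f$ modulo $\ell$ to which $t$ reduces and $\ell^v\,\|\,f(x,y)$.

\begin{lemma}\label{lem:family}
Let $\ell\notin\Sigma_1$. If $\xi_\ell(t)=\emptyset$, then $c(t)_\ell=0$. If $\xi_\ell(t)=(r,v)$, then $c(t)_\ell=v\,a(\ell,r)$, where $a(\ell,r)\in\F_p$ does not depend on $t$. If $\ell$ splits completely in $F$ and $r$ is the reduction of a cusp of width $1$, then $a(\ell,r)\ne0$.
\end{lemma}
\begin{proof}
In the first case $E_t$ has good reduction at $\ell$. In general, $c(t)$ is the specialization of the class of the $p$-torsion of the universal curve, which is an \'etale cohomology class on $Y_\theta$ over $\Z[1/\Sigma_1]$. Restrict this class to the strict henselization of $\PP^1$ at the closed point $(\ell,r)$, with the cusp removed. By Kummer theory it becomes a multiple of the class of a local equation for the cusp. The Tate curve shows that the multiple is nonzero when the width is $1$. The local equation has valuation $v$ at $t$, so the lemma follows from Lemma~\ref{lem:local}.
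\end{proof}

Put $w_\ell(\emptyset)=0$ and $w_\ell(r,v)=v\,a(\ell,r)\delta_\ell$. For $\ell\in\Sigma_1$ there are only finitely many possibilities for the local class of $c(t)$. Hence there is a constant $B$ such that, for all $t$,
\begin{equation}\label{eq:sum}
R(c(t))\equiv\sum_{\ell\notin\Sigma_1}w_\ell(\xi_\ell(t))\pmod{T^{-B}\Omega}.
\end{equation}
Implied constants below may depend on $f$ and $\Sigma_1$.

\begin{lemma}\label{lem:large}
Fix $0<\eta<1/10$ and a power $m$ of $p$. As $X\to\infty$, the number of $t$ of height at most $X$ for which $f(x,y)$ has a prime factor $\ell>X^\eta$ with $m_\ell\ge m$ is $O_\eta(X^2/m)+o(X^2)$.
\end{lemma}
\begin{proof}
It suffices to treat one irreducible factor $g$ of $f$. Let $C$ be a constant. For $\ell\le CX^2$, each root of $g$ modulo $\ell$ defines a lattice of index $\ell$, which has $O(X^2/\ell+1)=O(X^2/\ell)$ primitive points in $[-X,X]^2$. The primes with $m_\ell\ge m$ fill a proportion $1/m$ of the reduced classes modulo $pm$. The sum of $1/\ell$ over those in $(X^\eta,CX^2]$ is therefore $O_\eta(1/m)+o(1)$. This finishes the proof if $\deg g\le2$.

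It remains to count, for a cubic $g$, the primitive pairs with $|g(x,y)|=n\ell$, where $\ell>X^2$ and $m_\ell\ge m$. Here $n\ll X$. Such a pair lies in one of $\rho(n)$ lattices of index $n$ on which $n\mid g$, where $\rho(n)$ is the number of zeros of $g$ in $\PP^1(\Z/n\Z)$. The function $\rho$ is multiplicative and bounded on prime powers, and $\sum_{q\le z}\rho(q)/q=\log\log z+O(1)$, the sum being over primes.

Fix one such lattice $\mathcal L$. As $g$ has no rational zero, the nonzero vectors of $\mathcal L$ have length $\gg n^{1/3}$. So for every $D\geq1$, each coset of $D\mathcal L$ in $\mathcal L$ has
$$\frac{4X^2}{nD^2}+O\bigl(Xn^{-1/3}\bigr)$$
points in $[-X,X]^2$.

The pairs to be counted satisfy $(g/n)^{p-1}\equiv1\pmod{pm}$. Scaling a vector by $h\equiv1\pmod p$ multiplies the left side by $h^{3(p-1)}$, and $p\nmid3(p-1)$. Hence this congruence holds on a proportion at most $1/m$ of the cosets of $pm\mathcal L$. For primes $q\notin\Sigma_1$ with $q\nmid n$, the condition $q\mid g/n$ has density $(\rho(q)(q-1)+1)/q^2$ in $\mathcal L$. We remove these conditions for $q\le X^{1/100}$ with Selberg's upper bound sieve \cite[Ch.~7]{fi}. The number of pairs left in $\mathcal L$ is
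$$\ll\frac{X^2}{mn\log X}\prod_{q\mid n}\Bigl(1+\frac8q\Bigr)+O_m\bigl(X^{11/10}n^{-1/3}\bigr).$$
Multiply by $\rho(n)$ and sum over $n\ll X$. The first term contributes $O(X^2/m)$, since $\sum_{n\ll X}\rho(n)n^{-1}\prod_{q\mid n}(1+8/q)\ll\log X$. The second contributes $o(X^2)$.
\end{proof}

For the small primes we use a version of the Kubilius model \cite{kubilius}. Let $\Xi_\ell$, for $\ell\notin\Sigma_1$, be independent random variables, each distributed like the type of a uniformly random point of $\PP^1(\Z_\ell)$. Thus, for each root $r$ and each $v\ge1$,
$$\Prob\bigl(\Xi_\ell=(r,v)\bigr)=\frac{\ell-1}{(\ell+1)\ell^v}.$$

\begin{lemma}\label{lem:model}
Fix $0<\eta<1/10$ and put $z=X^\eta$. If $t$ is uniformly random among the points of height at most $X$, then the total variation distance between $(\xi_\ell(t))_{\ell\le z}$ and $(\Xi_\ell)_{\ell\le z}$ is $O(\eta)+o(1)$.
\end{lemma}
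\begin{proof}
For a list of types $\xi=(\xi_\ell)_{\ell\le z}$, let $n(\xi)$ be the product of the powers $\ell^v$ that occur in it. The expectation of $\log n(\Xi)$ is $O(\log z)$, so $\Prob(n(\Xi)>X^{1/100})=O(\eta)$.

Suppose $n=n(\xi)\le X^{1/100}$. We count the pairs in $[-X,X]^2$ that are nonzero modulo every prime $\ell\le z$ and have the types $\xi$. They are obtained from a union of classes modulo $n^2$ by a sieve of dimension at most $p-1$. The remainder for a squarefree modulus $D\le X^{1/10}$ is $O(Xn^2D)$. By the fundamental lemma of the sieve \cite[Ch.~6]{fi}, with level $X^{1/10}$, the number of these pairs is
$$4X^2\prod_{\ell\le z}(1-\ell^{-2})\cdot\Prob(\Xi=\xi)\bigl(1+O(e^{-1/(10\eta)})\bigr)+O(X^{3/2}).$$
There are $O(X^{1/50})$ such lists $\xi$. Altogether only $O(X^2/z)$ of the pairs counted are imprimitive. Summing over $\xi$ gives the lemma.
\end{proof}

\begin{lemma}\label{lem:spread}
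Let $m\ge p$ be a power of $p$. Then
$$\limsup_{z\to\infty}\ \Prob\Bigl(\sum_{\ell\le z}w_\ell(\Xi_\ell)\in T^{-m/p}\Omega\Bigr)\le p^{-m/3}.$$
\end{lemma}
\begin{proof}
Let $0\le j<m/3$. The elements $g\in G_F$ with $\ord(\kappa(g)-1)=m$ and $\ord u(g)=j$ form an open set. It is stable under conjugation by $h\in G_\Q$, because
$$u(hgh^{-1})=\psi\kappa(h)u(g)+(1-\kappa(g))u(h).$$
It is nonempty, because $u(hg)=u(h)+u(g)$ for $h\in H$ and $u(H)=\Omega$. By Chebotarev's theorem it contains $\varphi_\ell$ for a set of primes of positive density. For these primes, \eqref{eq:delta} gives $\ord\delta_\ell=2j-m<-m/p$.

Let $W$ be the finite group $T^{-m}\Omega/T^{-m/p}\Omega$. By Lemma~\ref{lem:family}, each of these primes has a root $r$ with $a(\ell,r)\ne0$. We can therefore find an element $b_j\in W$ of valuation $2j-m$ and a subset $\mathcal P_j$ of these primes such that $\sum_{\ell\in\mathcal P_j}1/\ell=\infty$ and each $\ell\in\mathcal P_j$ has a root $r$ with $w_\ell(r,1)=b_j$ in $W$. The $b_j$ are linearly independent, and the sets $\mathcal P_j$ are disjoint.

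For large $\ell\in\mathcal P_j$, the $W$-valued variable $w_\ell(\Xi_\ell)$ is $0$ with probability at least $1/2$, and is $b_j$ with probability $\gg1/\ell$. If $\chi$ is a character of $W$ with $\chi(b_j)\ne1$, it follows that the mean of $\chi(w_\ell(\Xi_\ell))$ has modulus at most $1-\epsilon/\ell$, for some $\epsilon=\epsilon(p)>0$.

Let $Z$ be the part of our sum that comes from $\bigcup_j\mathcal P_j$. As $z\to\infty$, the mean of $\chi(Z)$ tends to zero unless $\chi$ kills every $b_j$. By Fourier inversion, $Z$ takes each value in $W$ with probability at most $p^{-m/3}+o(1)$. The rest of the sum is independent of $Z$, so conditioning on it proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta$ be arbitrary, with $\mathcal E_\theta\neq\emptyset$. The curve $Y_\theta$ is defined as above. The reduction type of $E_t$ is locally constant on $Y_\theta(\Q_p)$, so the $t$ with $E_t\in\mathcal E_\theta$ have positive lower density. Each curve arises from boundedly many $t$, and the multiplicative height of $j(E_t)$ is comparable to a fixed power of the height of $t$. So it is enough to show that the $t$ for which the conjecture fails have density zero.

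One of $\theta$ and $\omega\theta^{-1}$ is unramified at $p$. Passing to the quotient curve gives an isomorphism $Y_\theta\cong Y_{\omega\theta^{-1}}$, so we may assume that $\theta$ is unramified. If $\theta$ is odd, then $\mu(E)=0$ for all $E\in\mathcal E_\theta$ by \cite[Prop.~5.10]{greenberg}.

Suppose that $\theta$ is even. By Lemma~\ref{lem:reciprocity}, it suffices to show that $R(c(t))=0$ only on a set of density zero. Fix $0<\eta<1/10$, and then a power $m\ge p$ of $p$ with $m/p\ge B$. A prime with $m_\ell<m$ has $\delta_\ell\in T^{-m/p}\Omega$. If $t$ has height at most $X$ and is not counted in Lemma~\ref{lem:large}, then \eqref{eq:sum} gives
$$R(c(t))\equiv\sum_{\ell\le X^\eta}w_\ell(\xi_\ell(t))\pmod{T^{-m/p}\Omega}.$$
By Lemmas~\ref{lem:large}--\ref{lem:spread}, the upper density of the $t$ with $R(c(t))=0$ is at most
$$O_\eta(1/m)+O(\eta)+p^{-m/3}.$$
Let $m\to\infty$, and then let $\eta\to0$. This shows that $\mu(E)=0$ for almost all $E\in\mathcal E_\theta$, and the case $\theta=1$ is the last assertion of the theorem.
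\end{proof}

\begin{remark}
For $\theta=1$ and $\Sigma_0=\{p\}$, the class $u\bmod T$ is a nonzero multiple of the Kummer class of $p$. This gives an explicit test for a curve $E\in\mathcal E_1$. Among the primes $\ell\equiv1\pmod p$ at which $E[p]$ is ramified, suppose that just one has the largest $m_\ell$, and that $p$ is not a $p$th power modulo this prime. Then $R(c)$ has a pole, so $\mu(E)=0$. The test applies to $X_1(11)$ with $p=5$.
\end{remark}

\section{The $\lambda$-Invariants at Prime Level Follow a Geometric Law}\label{sec:prime}

Now let $p\ge5$ be any prime, and let $N\equiv1\pmod p$ be prime. By Mazur \cite{mazur77}, there is a newform in $S_2(\Gamma_0(N))$ whose coefficients satisfy $a_\ell\equiv1+\ell$ for all $\ell\ne N$, modulo some prime above $p$. Such a form is ordinary at that prime. Its Galois representation is absolutely irreducible with cyclotomic determinant. By \cite[Prop.~2.1]{ribet}, it contains a lattice $L$ whose reduction is a nonsplit extension
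$$0\to k\to L/\varpi L\to k(\omega)\to0.$$
We call $L$ an \emph{Eisenstein lattice of level $N$}. The $5$-adic Tate module of $X_1(11)$ is an example.

\begin{theorem}\label{thm:prime}
Let $j\ge0$. Among the primes $N\equiv1\pmod p$, those for which every Eisenstein lattice $L$ of level $N$ has $\mu(L)=0$ and $\lambda(L)=2j$ have density $(p-1)/p^{j+1}$. In particular, $\mu(L)=0$ for a set of levels of density one, and every even integer $2j\geq0$ occurs as $\lambda(L)$.
\end{theorem}

We take $\theta=1$, $\Sigma_0=\{p\}$ and $\Sigma=\{p,N\}$, so that $\psi=\omega$ and $F=\Q(\mu_p)$. For $g\in G_F$ put
$$P(g)=u(g)u'(g)+(\kappa(g)-1)e(g)\in\Omega.$$
Then $P(\varphi_N)=(\kappa(\varphi_N)-1)\delta_N$.

\begin{proposition}\label{prop:lambda}
If $P(\varphi_N)\ne0$, then every Eisenstein lattice of level $N$ has $\mu(L)=0$ and $\lambda(L)=\ord P(\varphi_N)$.
\end{proposition}
\begin{proof}
The class $c$ is nonzero, and it is trivial at $p$. Since $H^2(G_{\{p\}},k(\omega^2))=0$, duality shows that no such class is unramified outside $p$. Hence $c$ is ramified at $N$, and $R(c)=c_N\delta_N$ with $c_N\ne0$. Lemma~\ref{lem:reciprocity} gives $\mu(L)=0$. With the notation of its proof, we compute
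$$\varepsilon=\sum_i(-1)^i\dim_kH^i(C(\VV))=\sum_i(-1)^i\operatorname{rank}_OH^i(C(\LL))$$
in two ways.

We begin with $\LL$. We have $H^0(C(\LL))=0$, and $H^1(C(\LL))$ is a torsion $O[[T]]$-submodule of $H^1(G_\Sigma,\LL)$. The latter module is torsion-free. Indeed, $\VV$ has no invariants, and for a distinguished polynomial $h$, the restriction of $\LL/h$ to $G_{\Q_\infty}$ is a sum of copies of $L$, which has no invariants by absolute irreducibility. So $H^1(C(\LL))=0$.

In \eqref{eq:pt}, the group $H^0(\Q_\infty,A)$ is finite for the same reason. The group $H^0(\Q_{\infty,p},A^-)$ is finite because the unit root of $x^2-a_px+p$ is not $1$. The representation is special at $N$, so its inertia invariants form a line on which Frobenius acts by $\pm N$. The sign is $+$, since this eigenvalue is $1$ modulo $\varpi$. As $N\equiv1\pmod p$ and $A\cong L\otimes\Q_p/\Z_p$, the group $H^0(\Q_{\infty,w},A)$ has corank one for each of the $m_N$ primes $w\mid N$. Therefore
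\begin{equation}\label{eq:first}
\varepsilon=\lambda(L)+m_N.
\end{equation}

Next, \eqref{eq:ext} gives an exact triangle $C_1\to C(\VV)\to C_2$, where
$$C_1=\Cone\bigl(\RG(G_\Sigma,\Omega(\kappa))\to\RG(\Q_p,\Omega(\kappa))\bigr)[-1],\qquad C_2=\RG(G_\Sigma,\Omega(\omega\kappa)).$$
Let $C_1^0$ and $C_2^0$ be the same complexes with $\{p\}$ in place of $\Sigma$. Since $H^2(G_{\{p\}},\mu_p)=0$, the only cohomology of $C_2^0$ is $H^1=\Omega u$. The complex $C_1^0$ computes cohomology with compact support. By Poitou--Tate duality its only cohomology is $H^2$, and pairing with $u'$ identifies this group with $\Omega$. Under this identification the image of $y\in H^1(\Q_p,\Omega(\kappa))$ is $\pm\inv_p(y\cup u')$.

By the localization sequence at $N$, the cone of each map $C_i^0\to C_i$ has cohomology only in degree two. That cohomology is $\Omega/(\kappa(\varphi_N)-1)$, of length $m_N$. So $H^1(C_2)=\Omega u$ and $H^2(C_2)$ has length $m_N$, while $C_1$ has only an $H^2$, which contains $\Omega$ with colength $m_N$. We obtain an exact sequence
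$$0\to H^1(C(\VV))\to\Omega u\xrightarrow{\ \partial\ }H^2(C_1)\to H^2(C(\VV))\to H^2(C_2)\to0,$$
and $C(\VV)$ has no other cohomology. Over $\K$, the element $\partial u$ is, up to sign, the image of the restriction of $y$ to $G_{\Q_p}$, where $(y,u)$ is the cocycle in Lemma~\ref{lem:reciprocity}. By \eqref{eq:reciprocity} it corresponds to $\pm R(c)\in\K$. Thus $\partial$ is injective, with cokernel of length $m_N+\ord R(c)$. It follows that
$$\varepsilon=2m_N+\ord\delta_N=m_N+\ord P(\varphi_N).$$
Comparison with \eqref{eq:first} finishes the proof.
\end{proof}

Put $s=(1+T)^{1/2}-(1+T)^{-1/2}$. Then $\Omega=\F_p[[s]]$, and the eigenspaces of $\iota$ are $\Omega^+=\F_p[[s^2]]$ and $\Omega^-=s\Omega^+$. Let $e^-=(e-\iota e)/2$.

\begin{lemma}\label{lem:image}
On $G_F$ we have $e=uu'/2+e^-$. The map
$$(\kappa,u,e^-):G_F\to\Gamma\times\Omega\times\Omega^-$$
carries Haar measure to the product of the three Haar measures.
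\end{lemma}
\begin{proof}
The pointwise product $uu'$ and the cochain $e+\iota e$ both have coboundary $-u\cup u'-u'\cup u$. Their difference is therefore a cocycle with values in $\Omega(\omega^2)$. The groups $H^0$ and $H^2$ of $G_{\{p\}}$ with coefficients in $\F_p(\omega^2)$ vanish, and $\omega^2$ is even, so $H^1$ vanishes too. The difference is thus a coboundary, and it vanishes on $G_F$. This proves the first claim.

The equation $de=-u\cup u'$ shows that our map is a homomorphism for the group law
$$(\gamma,a,b)(\gamma',a',b')=\Bigl(\gamma\gamma',\ a+\gamma a',\ b+b'+\tfrac12\bigl(a\,\iota(\gamma a')-\iota(a)\,\gamma a'\bigr)\Bigr).$$
The image surjects onto $\Gamma\times\Omega$ because $u(H)=\Omega$. The commutator of $(1,a,b)$ and $(1,1,b')$ is $(1,0,a-\iota a)$, so the image also contains $\Omega^-$. Hence the map is surjective. The product measure is invariant under left translations, so it is the Haar measure of the target.
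\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
By Lemma~\ref{lem:cochains}, the formula
$$\sigma=\begin{pmatrix}\omega^2&\omega\kappa^{-1}u&e\\0&\omega\kappa^{-1}&u'\\0&0&1\end{pmatrix}$$
defines a representation $G_{\{p\}}\to\mathrm{GL}_3(\Omega)$. For $g\in G_F$, the $2\times2$ minors of $\sigma(g)-1$ generate the ideal $(P(g))$. The set $U_n=\{g\in G_F:\ord P(g)\ge n\}$ is therefore open, closed and stable under conjugation. By Chebotarev's theorem, the relative density of the primes $N\equiv1\pmod p$ with $\varphi_N\in U_n$ is the measure of $U_n$ in $G_F$.

By Lemma~\ref{lem:image},
$$\kappa^{-1/2}P=\tfrac12(\kappa^{1/2}+\kappa^{-1/2})\,u\,\iota(u)+(\kappa^{1/2}-\kappa^{-1/2})\,e^-.$$
Both summands lie in $\Omega^+$, so $\ord P$ is even or infinite. Condition on a value $\kappa\ne1$, and put $m=\ord(\kappa-1)$, which is a power of $p$. The two summands are then independent. The first has valuation $2\ord u$, with $u$ uniform in $\Omega$. The second is uniform in $s^{m+1}\Omega^+$.

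If $2j\le m+1$, then $\ord P\ge2j$ exactly when $\ord u\ge j$, which has probability $p^{-j}$. If $2j>m+1$, we first need $\ord u\ge(m+1)/2$, and given this the sum is uniform in $s^{m+1}\Omega^+$. The probability is then
$$p^{-(m+1)/2}\cdot p^{-(j-(m+1)/2)}=p^{-j}.$$
So $U_{2j}$ has measure $p^{-j}$ for every $j$. The primes with $P(\varphi_N)=0$ thus have density zero, and those with $\ord P(\varphi_N)=2j$ have relative density $p^{-j}-p^{-j-1}$. Proposition~\ref{prop:lambda} gives the theorem.
\end{proof}

\section{A Conjecture}\label{sec:conj}

Each of our theorems leaves an exceptional set of density zero. For $\theta=1$ and $\Sigma_0=\{p\}$, both sets would be empty if the following statement held.

\begin{conjecture}
The Laurent series $\delta_\ell$, for primes $\ell\equiv\pm1\pmod p$, are linearly independent over $\F_p$.
\end{conjecture}

Indeed, after an isogeny the extension \eqref{eq:ext} is nonsplit. As in the proof of Proposition~\ref{prop:lambda}, it is then ramified at some $\ell\ne p$, so $R(c)$ is a nontrivial linear combination of these series.

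Theorem~\ref{thm:main} is not uniform in $\theta$, so it gives no information about the quadratic twists of one fixed curve. The method also uses the reducibility of $E[p]$ throughout, and we have no result in the irreducible case.

\end{document}
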